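\documentclass[12pt,notitlepage]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\md}[1]{\,(\mathrm{mod}\ #1)}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\real}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[An elementary approach to the fourth moment along a coset]{An elementary approach to the fourth moment along a coset, and the Weyl bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short elementary proof of the Petrow--Young bound for the fourth moment of Dirichlet $L$-functions along a coset, for all moduli and with the same uniformity in $t$. Spectral theory is replaced by the reduction of plane lattices, an orthogonality relation on a finite projective line, and two counting lemmas. Together with the earlier paper of Petrow and Young on cube-free conductors, this yields the Weyl bound for every Dirichlet $L$-function.
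\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Weyl bound and the cubic moment}
The purpose of this paper is to simplify the proof of the following theorem of Petrow and Young \cite{PY23}.

\begin{theorem}\label{thm:weyl}
If $\chi$ is a primitive character modulo $q$ and $t\in\R$, then
\[
L(1/2+it,\chi)\ll_\eps (q(1+|t|))^{1/6+\eps}.
\]
\end{theorem}

The case $q=1$ is due to Weyl and Hardy--Littlewood. Conrey and Iwaniec \cite{CI} reached the exponent $1/6$ in the $q$-aspect for quadratic characters, and Petrow and Young \cite{PY20} did so for all characters of cube-free conductor. Both papers bound a cubic moment. Let $\mathcal H_{it_j}(m,\overline\chi^2)$ be the set of Hecke--Maass newforms with level $m$, central character $\overline\chi^2$ and spectral parameter $t_j$, and put
\[
\mathcal M_\chi(T_1,T_2)=\sum_{T_1\le |t_j|<T_2}\sum_{m\mid q}\sum_{f\in\mathcal H_{it_j}(m,\overline\chi^2)}L(1/2,f\otimes\chi)^3+\int_{T_1\le|t|<T_2}|L(1/2+it,\chi)|^6\,dt.
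\]
Every term is nonnegative, by a theorem of Guo \cite{Guo}.

\begin{theorem}\label{thm:cubic}
There is an absolute constant $C$ such that, for every primitive non-real $\chi$ modulo $q$ and every $\delta>0$,
\[
\mathcal M_\chi(0,T)\ll_\eps T^Cq^{1+\eps}\quad(T\ge1),\qquad
\mathcal M_\chi(T,T+1)\ll_{\delta,\eps}(qT)^{1+\eps}\quad(T\ge q^\delta).
\]
For real $\chi$ the same holds with $dt$ replaced by $\min(1,t^2)\,dt$.
\end{theorem}

In \cite{PY20} the cubic moment is transformed, for any $q$, into a sum resembling $\sum_{\psi\md q}|L(1/2,\psi)|^4g(\chi,\psi)$, where
\begin{equation}\label{eq:g}
g(\chi,\psi)=\sum_{t,u\md q}\chi(t)\overline\chi(t+1)\overline\chi(u)\chi(u+1)\psi(ut-1).
\end{equation}
Square-root cancellation in \eqref{eq:g} settles the cube-free case. For general $q$ it fails on certain cosets of characters $\psi$, and \cite{PY20} reduces Theorem \ref{thm:cubic} to two conjectures. Proving them is the content of \cite{PY23}, and that is the work we redo here. We take from \cite{PY20} the same results that \cite{PY23} takes; they are stated in Section \ref{sec:input}, and we claim no simplification of them. No result of \cite{PY23} is used.

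\subsection{The fourth moment over a coset}
The heart of \cite{PY23} is the next theorem. Let $q^*$ be the smallest positive integer whose cube is divisible by $q^2$.

\begin{theorem}\label{thm:fourth}
If $\chi$ is primitive modulo $q$, $d\mid q$ and $T\ge1$, then
\begin{equation}\label{eq:fourth}
\int_{-T}^T\sum_{\psi\md d}|L(1/2+it,\chi\psi)|^4\,dt\ll_\eps T\lcm(d,q^*)(qT)^\eps.
\end{equation}
\end{theorem}

The proof in \cite{PY23} passes through hyper-Kloosterman sums, the Kuznetsov formula at a pair of cusps, bases of oldforms, bounds towards the Ramanujan conjecture, the spectral large sieve and a fourth moment of $\mathrm{GL}_2$ $L$-functions. Ours needs none of these. After the approximate functional equation it uses no summation formula, and no exponential sum deeper than a Gauss sum. It is given in full in Sections \ref{sec:reduction}--\ref{sec:lattices}.

\subsection{A shifted divisor sum}
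Theorem \ref{thm:fourth} reduces to an estimate for a sum over solutions of a determinant equation. Let $W(x,y,z)$ be a smooth function on $\R^2\times\R^2\times\R$, supported where $|x|\asymp|y|\asymp1$ and $z\ll1$, whose partial derivatives of order $j$ are $O_j(1)$. Write
\[
\mathcal P_d=\{(m,n)\in\Z^2:\gcd(m,n)=\gcd(mn,d)=1\}.
\]
For $k\mid d$, $\gcd(\ell,k)=1$ and $N,H>0$, put
\begin{equation}\label{eq:S}
S=\sum_{\substack{h\ne0\\ \gcd(h,k)=1}}\ \sum_{\substack{(m,n),(m',n')\in\mathcal P_d\\ mn'-m'n=hd}}e_k(\ell h\,\overline{m'n})\,W\Big(\frac{(m,n)}N,\frac{(m',n')}N,\frac hH\Big).
\end{equation}

\begin{theorem}\label{thm:shifted}
If $k^2\mid d$, then $S\ll_\eps d^\eps N^2(1+H/k)$.
\end{theorem}

\subsection{A sketch}
Take $q=p^3$, $d=p^2$, $k=H=p$ and $N=q^{1/2}$. Then $S$ has about $p^4$ terms, and we want $S\ll p^{3+\eps}$. The vectors $(m,n)$ and $(m',n')$ lie in a common lattice $m\equiv an\md d$. If $g_a$ is a reduced basis of this lattice, then
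\[
\begin{pmatrix}m&m'\\ n&n'\end{pmatrix}=g_a\begin{pmatrix}u_1&v_1\\ u_2&v_2\end{pmatrix}.
\]
There are about $p^2$ choices for each factor, and they vary independently, so $S$ is a bilinear form. The phase depends on $g_a$ only through a unit and a linear form modulo $p$, up to scaling. It depends on $u,v$ only through two points of $\PP^1(\mathbb F_p)$. It is therefore an entry of a fixed matrix of size about $p^2\times p^2$, and orthogonality shows that this matrix has norm $O(p)$. Counting shows that each row and each column is used $O(p^\eps)$ times in mean square. Hence $S\ll p^{1+\eps}\cdot p\cdot p^{1+\eps}$.

\subsection{Remarks on related work}
Theorem \ref{thm:fourth} is the analogue of Iwaniec's bound \cite{Iwaniec} for the fourth moment of $\zeta$ over $[T,T+T^{2/3}]$. Jutila \cite{Jutila} reproved that bound without spectral theory, by applying Voronoi summation on Farey arcs; this is the closest precedent known to us.

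Our plan of a large sieve inequality followed by two spacing problems comes from Bombieri and Iwaniec \cite{BI} and Iwaniec and Mozzochi \cite{IM}; see also \cite{Huxley}. So does the idea of counting coincident pairs by means of the matrix that carries one basis to the other. Lemma \ref{lem:rows} is a relative of Linnik's basic lemma (see \cite{EMV}) for split binary quadratic forms. Lemma \ref{lem:sieve} rests on Mackey's argument for the disjointness of principal series representations, written as a change of variables. The conductor drop \eqref{eq:drop}, the use of stationary phase on $g(\chi,\psi)$, and the grouping of the exceptional $\psi$ into cosets are taken from \cite{PY23}.

A proof of the Riemann hypothesis for Dirichlet $L$-functions, which would imply Theorems \ref{thm:weyl} and \ref{thm:fourth}, has recently been announced; see \cite{Liu}. That argument is far longer, and we make no use of it.

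\subsection{Organization}
Sections \ref{sec:charsum} and \ref{sec:cubic} deduce Theorems \ref{thm:weyl} and \ref{thm:cubic} from Theorem \ref{thm:fourth}. The later sections do not depend on them. Section \ref{sec:reduction} reduces Theorem \ref{thm:fourth} to Theorem \ref{thm:shifted}, which is proved in Sections \ref{sec:sieve} and \ref{sec:lattices}.

\subsection{Notation}
We write $e(x)=e^{2\pi ix}$ and $e_k(x)=e(x/k)$, and a bar over a residue denotes its inverse. Vectors are treated as columns, and $[u,v]=u_1v_2-u_2v_1$. An integer vector is primitive if its coordinates are coprime. Even for imprimitive $\xi$, we put $L(s,\xi)=\sum\xi(n)n^{-s}$. The value of $\eps>0$ may change from line to line, and implied constants may depend on it.

\section{A character sum to prime power modulus}\label{sec:charsum}

Let $\chi$ be primitive modulo $p^\gamma$ with $\gamma\ge2$. For odd $p$ the $p$-adic logarithm identifies $(1+p\Z_p)/(1+p^\gamma\Z_p)$ with $p\Z_p/p^\gamma\Z_p$. This gives Postnikov's formula
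\begin{equation}\label{eq:post}
\chi(1+x)=e_{p^\gamma}(\ell_\chi\log(1+x))\qquad(x\in p\Z_p),
\end{equation}
with an integer $\ell_\chi$ prime to $p$. In particular
\begin{equation}\label{eq:linear}
\chi(1+p^{\gamma-j}x)=e_{p^j}(\ell_\chi x)\qquad(1\le j\le\gamma/2).
\end{equation}
Formula \eqref{eq:linear} also holds for $p=2$ with a suitable odd $\ell_\chi$, since its left side is an additive character of $x$ of order $p^j$.

Both complete sums that we need are instances of one sum. Let $\chi$ and $\psi$ be primitive modulo $p^\gamma$ and $p^\beta$, where $1\le\beta\le\gamma$. Put $\varpi=p^{\gamma-\beta}$ and
\[
J=\sum_{r,s\md{p^\beta}}\chi(1-\varpi r)\chi(1-\varpi s)\overline\chi(1-\varpi^2rs)\psi(rs).
\]
For $\beta<\gamma$, replacing $r$ by $-r$ gives, up to sign, the sum in \cite[Conj.\ 6.6]{PY20}. For $\beta=\gamma$, the substitution $s=t+1$, $r=(1-ut)/s$ in \eqref{eq:g} gives $g(\chi,\psi)=\chi\psi(-1)J$. This vanishes if $p=2$, because $s(1-s)$ is even.

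\begin{lemma}\label{lem:J}
The following bounds hold with absolute implied constants.
\begin{enumerate}
\item If $\beta<\gamma$, then $J\ll p^\beta$.
\item If $\beta=\gamma\ge2$ and $p$ is odd, then $J\ll p^\beta\gcd(\ell_\chi^2+4\ell_\psi^2,\,p^{\lfloor\beta/3\rfloor})$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\beta=1<\gamma$, then $J$ is the square of a Gauss sum by \eqref{eq:linear}, and $|J|=p$. So let $\beta\ge2$. Put $n=\lfloor\beta/2\rfloor$, $A=\ell_\chi$, $B=\ell_\psi$ and
\[
f(z)=B\varpi^2z^2+Az-B.
\]
Let $\rho(j)$ be the number of roots of $f$ modulo $p^j$. It suffices to prove
\begin{equation}\label{eq:Jrho}
J\ll p^\beta\big(\rho(n)+\rho(\beta-n)\big).
\end{equation}
Indeed, in case (1) Hensel's lemma gives $\rho(j)=1$. In case (2), $\rho(j)$ is the number of square roots of $A^2+4B^2$ modulo $p^j$, which is at most $2\gcd(A^2+4B^2,p^{\lfloor j/2\rfloor})$, and $\lfloor j/2\rfloor\le\lfloor\beta/3\rfloor$ for $j\le\beta-n$.

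By \eqref{eq:linear}, replacing $s$ by $s(1+p^{\beta-n}x)$ multiplies a nonzero term of $J$ by
\[
e_{p^n}\Big(x\Big(B-\frac{As(1-\varpi r)}{(1-\varpi s)(1-\varpi^2rs)}\Big)\Big).
\]
Averaging over $x$, and doing the same for $r$, we may restrict $J$ to the terms with
\[
\frac{As(1-\varpi r)}{1-\varpi s}\equiv B(1-\varpi^2rs)\equiv\frac{Ar(1-\varpi s)}{1-\varpi r}\pmod{p^n}.
\]
Since $r(1-\varpi s)^2-s(1-\varpi r)^2=(r-s)(1-\varpi^2rs)$, these conditions say that $r\equiv s$ and $f(s)\equiv0\md{p^n}$. Thus $|J|\le p^{2(\beta-n)}\rho(n)$. This proves \eqref{eq:Jrho} if $\beta$ is even or $p\le3$.

Now let $\beta=2n+1$ and $p\ge5$. A pair of units $r\equiv s\md{p^n}$ can be written uniquely as $r=zy$, $s=z/y$ with $y=1+p^nx$ and $x$ modulo $p^{n+1}$. We have
\[
(1-\varpi r)(1-\varpi s)=(1-\varpi z)^2-\varpi z(y-1)^2/y,
\]
so the corresponding term of $J$, when nonzero, is
\[
\Theta(z)\,e_p\Big(\frac{-Azx^2}{(1-\varpi z)^2}\Big),\qquad\text{where}\quad\Theta(z)=\chi\Big(\frac{1-\varpi z}{1+\varpi z}\Big)\psi(z^2).
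\]
The sum of the last factor over $x$ has absolute value $p^{n+1/2}$ and depends only on $z$ modulo $p$. Hence
\[
|J|\le p^{n+1/2}\sum_{z}\Big|\sum_{x\md{p^{n+1}}}\Theta(z+p^nx)\Big|,
\]
where $z$ now runs over the roots of $f$ modulo $p^n$ for which $z(1-\varpi^2z^2)$ is a unit. By \eqref{eq:post}, $\Theta$ is locally $e_{p^\beta}$ of a function with derivative
\[
\frac{2B}z-\frac{2A}{1-\varpi^2z^2}=c(z)f(z),\qquad c(z)=\frac{-2}{z(1-\varpi^2z^2)}.
\]
This derivative has Taylor coefficients in $\Z_p$, and $p^{nj}/j\equiv0\md{p^\beta}$ for $j\ge3$. Therefore
\[
\Theta(z+p^nx)=\Theta(z)\,e_p\big(c(z)(p^{-n}f(z)x+\tfrac12f'(z)x^2)\big).
\]
If $p\nmid f'(z)$, the sum over $x$ has absolute value $p^{n+1/2}$. If $p\mid f'(z)$, it vanishes unless $p^{n+1}\mid f(z)$, and then all $p$ lifts of $z$ are roots modulo $p^{n+1}$. So $|J|\le p^\beta\rho(n)+p^{\beta-1/2}\rho(n+1)$, which proves \eqref{eq:Jrho}.
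\end{proof}

\section{The cubic moment}\label{sec:cubic}

In this section we assume Theorem \ref{thm:fourth}.

\subsection{Results from the cube-free paper}\label{sec:input}
To a primitive character $\chi$ modulo $q$, Petrow and Young \cite{PY20} attach a series
\[
Z(s_1,s_2,s_3,s_4)=\frac1{\varphi(q)}\sum_{\psi\md q}\frac{L(s_1,\psi)L(s_2,\psi)L(s_3,\psi)L(s_4,\overline\psi)}{L(s_1+s_4,\psi_0)}\,Z_{\rm fin}.
\]
Here $\psi_0$ is the principal character. The factor $Z_{\rm fin}$ depends on $\chi$ and $\psi$, is holomorphic for $\real s_j>0$, and satisfies $|Z_{\rm fin}|=\prod_{p\mid q}|Z_{{\rm fin},p}|$ for certain local series $Z_{{\rm fin},p}$. Let $Z_0$ be the term $\psi=\psi_0$, and let $Z_1=Z-Z_0$. Write $\chi_p,\psi_p$ for the $p$-components of $\chi,\psi$.

We use the following three results. In \cite{PY20} the last two are conditional on Conjecture 6.6 of that paper, which is Lemma \ref{lem:J}(1).

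\begin{enumerate}
\item[(A)] \cite[Thm.\ 6.9]{PY20} For primitive $\chi,\psi$ modulo a prime $p$, one has $g(\chi,\psi)\ll p$.

\item[(B)] \cite[Lem.\ 7.1]{PY20} If $p^\beta\,\|\,q$ and all $\real s_j\ge\sigma>1/2$, then
\[
Z_{{\rm fin},p}\ll_\sigma p^{(3/2+\eps)\beta}+p^{\beta/2}|g(\chi_p,\psi_p)|,
\]
where the second term is present only if $\psi_p$ is primitive. If $\sigma>1$ and $\psi_p$ is principal, then $Z_{{\rm fin},p}\ll_\sigma p^{(1+\eps)\beta}$.

\item[(C)] Theorem \ref{thm:cubic} follows from \cite[Conj.\ 8.2]{PY20}, which asserts the following. In the region where all $\real s_j>1/2$, the function $Z_1$ is holomorphic and $Z_0$ is meromorphic with poles only on the hyperplanes $s_j=1$. If all $\real s_j\ge\sigma>1$, then $Z_0\ll_\sigma q^\eps$. Finally, for $T\ge1$,
\begin{equation}\label{eq:Z}
\int_{-T}^T|Z_\nu(\sigma+it,\sigma+it,\sigma+it,\sigma-it)|\,dt\ll_\sigma q^{3/2+\eps}T^{1+\eps},
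\end{equation}
both for $\nu=1$, $\sigma>1/2$ and for $\nu=0$, $1/2<\sigma\le0.99$.
\end{enumerate}

Concerning real $\chi$ in (C): as explained in \cite[\S2.4]{PY20}, the assumption that $\chi$ is not quadratic serves only to bound from below the weight $|L(1+2it,\chi^2)|^{-2}$ of the continuous spectrum. For real $\chi$ this weight is $\gg\min(1,t^2)(q(1+|t|))^{-\eps}$, which accounts for the last sentence of Theorem \ref{thm:cubic}.

\subsection{Proof of Theorem \ref{thm:cubic}}
Everything in (C) except \eqref{eq:Z} is immediate from (B). Moving the contour in $\int_{(2)}L(s+z,\psi)e^{z^2}\,dz/z$ shows that
\begin{equation}\label{eq:cauchy}
L(\sigma+it,\psi)\ll_\sigma1+\int_\R|L(1/2+it+iy,\psi)|e^{-y^2}\,dy
\end{equation}
for $\sigma>1/2$, where we suppose $\sigma\le0.99$ if $\psi$ is principal. By Minkowski's inequality, Theorem \ref{thm:fourth} therefore holds on the line $\sigma$ as well, with the principal character omitted if $\sigma>0.99$.

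For $p^\beta\,\|\,q$, put $k_p=\gcd(\ell_{\chi_p}^2+4\ell_{\psi_p}^2,p^{\lfloor\beta/3\rfloor})$ if $p$ is odd, $\beta\ge2$ and $\psi_p$ is primitive. Otherwise put $k_p=1$. Let $k(\psi)=\prod_pk_p$, so that $k(\psi)^3\mid q$. By (A), (B) and Section \ref{sec:charsum},
\[
Z_{\rm fin}\ll_\sigma q^{3/2+\eps}k(\psi).
\]

Fix $k$, and consider the $\psi$ with $k(\psi)=k$. For each $p\mid k$ there are at most two possibilities for $\ell_{\psi_p}$ modulo $k_p$. By \eqref{eq:linear}, these residues determine $\psi$ on the integers congruent to $1$ modulo $q/k$. So these $\psi$ lie in $O(q^\eps)$ cosets of the group of characters modulo $q/k$. Each such coset contains a primitive character, namely $\prod_{p\mid k}\psi_p\prod_{p\nmid k}\chi_p$. Also $q^*\mid q/k$, since $k^3\mid q$. By Theorem \ref{thm:fourth} with $d=q/k$, the left side of \eqref{eq:Z} is
\[
\ll_\sigma q^{1/2+\eps}\sum_{k^3\mid q}k\cdot\frac{qT}k(qT)^\eps\ll q^{3/2+\eps}T^{1+\eps}.
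\]
This proves \eqref{eq:Z}, and with it the theorem. \qed

\subsection{Proof of Theorem \ref{thm:weyl}}
We may assume $q>1$. Take $\delta$ small in Theorem \ref{thm:cubic} and discard the cusp forms by positivity. For every real $U$ we get
\[
\int_U^{U+1}|L(1/2+iy,\chi)|^6\min(1,y^2)\,dy\ll(q(1+|U|))^{1+\eps}.
\]
Since $|y|^{-2/5}$ is locally integrable, H\"older's inequality gives
\[
\int_U^{U+1}|L(1/2+iy,\chi)|\,dy\ll(q(1+|U|))^{1/6+\eps}.
\]
By \eqref{eq:cauchy}, the asserted bound holds on the line $\real s=1/2+\eps$. The functional equation transfers it to $\real s=1/2-\eps$, and the Phragm\'en--Lindel\"of principle gives it on the critical line. \qed

\section{Reduction of Theorem \ref{thm:fourth} to Theorem \ref{thm:shifted}}\label{sec:reduction}

By positivity we may replace $d$ with $\lcm(d,q^*)$. Then $q=dk$ with $k^2\mid d$, and $d$ has the same prime factors as $q$. Fix a real $w\in C_c^\infty(0,\infty)$ equal to $1$ on $[1/2,2]$. For a character $\xi$ modulo $q$, put
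\[
D_N(t,\xi)=\sum_n\xi(n)n^{-it}w(n/N).
\]

\subsection{Dirichlet polynomials}
For $|t|\le T$ we have the standard inequality
\begin{equation}\label{eq:afe}
L(1/2+it,\xi)\ll q^\eps\Big(1+\sum_NN^{-1/2}\int_\R|D_N(t+y,\xi)|\frac{dy}{1+y^2}\Big),
\end{equation}
where $N$ runs over the powers of $2$ in $[1,(qT)^{1/2+\eps}]$. We recall the derivation, since $\xi$ may be imprimitive.

Passing to the primitive character $\xi^*$ that induces $\xi$ costs a factor $q^\eps$. By \cite[Thm.\ 5.3, Prop.\ 5.4]{IK},
\[
L(1/2+it,\xi^*)\ll1+\Big|\sum_n\frac{\xi^*(n)V(n)}{n^{1/2+it}}\Big|,\qquad x^jV^{(j)}(x)\ll_{j,A}\Big(1+\frac x{\sqrt{qT}}\Big)^{-A}.
\]
Write $n=n_0n_1$ with $n_0\mid q^\infty$ and $\gcd(n_1,q)=1$, and note that $\sum n_0^{-1/2}\ll q^\eps$. A dyadic partition cuts the sum over $n_1$ into pieces $N^{-1/2}\sum_n\xi(n)n^{-it}U(n/N)$, where $U$ is supported in $[1/2,2]$ and has bounded derivatives. The pieces with $N>(qT)^{1/2+\eps}$ contribute $O(1)$. In the others, write $U=Uw$ and apply Mellin inversion to $U$. This gives \eqref{eq:afe}.

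\subsection{Opening the fourth power}
By \eqref{eq:afe} and Minkowski's inequality, Theorem \ref{thm:fourth} follows from the next proposition, applied with $T+|y|$ in place of $T$.

\begin{proposition}
For $N,T\ge1$ we have
\[
\int_{-T}^T\sum_{\psi\md d}|D_N(t,\chi\psi)|^4\,dt\ll(qN)^\eps\,dN^2\Big(T+\frac{N^2}q\Big).
\]
\end{proposition}

\begin{proof}
Extracting a common divisor gives $|D_N|^2=\sum_{\gcd(c,q)=1}F_{N/c}$, where
\[
F_M(t,\xi)=\sum_{(m,n)\in\mathcal P_q}\xi(m)\overline\xi(n)(m/n)^{-it}w(m/M)w(n/M).
\]
Only $c\ll N$ contribute. By Minkowski's inequality it suffices to show that
\begin{equation}\label{eq:F}
\int_{-T}^T\sum_{\psi\md d}|F_M(t,\chi\psi)|^2\,dt\ll q^\eps\,dTM^2\Big(1+\frac{M^2}{qT}\Big).
\end{equation}

Fix a Schwartz function $\Omega\ge0$ such that $\Omega\ge1$ on $[-1,1]$ and $\widehat\Omega(y)=\int\Omega(t)e^{-ity}dt$ has compact support. Inserting $\Omega(t/T)$ bounds the left side of \eqref{eq:F} by
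\[
\varphi(d)T\sum_{\substack{(m,n),(m',n')\in\mathcal P_q\\ mn'\equiv m'n\md d}}\chi(mn')\overline\chi(m'n)\,\widehat\Omega\Big(T\log\frac{mn'}{m'n}\Big)\,w\Big(\frac mM\Big)w\Big(\frac nM\Big)w\Big(\frac{m'}M\Big)w\Big(\frac{n'}M\Big).
\]
The terms with $mn'=m'n$ have $(m,n)=(m',n')$, and contribute $O(M^2)$ to the sum.

Sort the other terms by $d_1=\gcd(mn'-m'n,q)$, which is a multiple of $d$. Put $k_1=q/d_1$. Then $k_1^2\mid d_1$ and $\mathcal P_q=\mathcal P_{d_1}$, and the terms in question are those with $mn'-m'n=hd_1$, $h\ne0$ and $\gcd(h,k_1)=1$. As $q\mid d_1^2$, the map $x\mapsto\chi(1+d_1x)$ is an additive character $e_{k_1}(\ell x)$. As $\chi$ is primitive, $\gcd(\ell,k_1)=1$. Thus
\begin{equation}\label{eq:drop}
\chi(mn')\overline\chi(m'n)=\chi(1+hd_1\overline{m'n})=e_{k_1}(\ell h\,\overline{m'n}).
\end{equation}
These terms therefore form a sum \eqref{eq:S} with $d_1,k_1,M$ in place of $d,k,N$, with $H=M^2/(d_1T)$, and with
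\[
W(x,y,z)=w(x_1)w(x_2)w(y_1)w(y_2)\,\widehat\Omega\Big(T\log\Big(1+\frac z{Tx_2y_1}\Big)\Big),
\]
taken to be zero where the logarithm is undefined. This $W$ has the required support and derivative bounds uniformly in $T\ge1$. Since $H/k_1=M^2/(qT)$, Theorem \ref{thm:shifted} gives \eqref{eq:F}.
\end{proof}

\section{A large sieve inequality on the projective line}\label{sec:sieve}

Let $\PP$ be the set of $u\in(\Z/k\Z)^2$ with $\gcd(u_1,u_2,k)=1$, taken up to multiplication by units. Let $\mathcal C$ be the set of pairs $(\alpha,\lambda)$, where $\alpha$ is a unit and $\lambda$ is such a vector, taken up to $(\alpha,\lambda)\sim(t^2\alpha,t\lambda)$ for units $t$. Put
\[
K(\alpha,\lambda;u,v)=e_k\Big(\frac{\alpha[u,v]}{[\lambda,u][\lambda,v]}\Big)
\]
if the three brackets are units modulo $k$, and $K=0$ otherwise. This defines a matrix with rows indexed by $\mathcal C$ and columns indexed by $\PP\times\PP$.

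\begin{lemma}\label{lem:sieve}
The $\ell^2$ operator norm of $K$ is $O(k^{1+\eps})$.
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, $K$ is, up to a permutation of its rows, the tensor product of the corresponding matrices for the prime powers exactly dividing $k$. So it suffices to prove the bound $O(k)$ when $k$ is a power of a prime $p$. We may assume $k>8$.

Fix a representative $\lambda$ of each point of $\PP$. For a character $\eta$ modulo $k$, define a function on $\PP\times\PP$ by
\[
f_{\eta,\lambda}(u,v)=\eta([u,v])\,\overline\eta([\lambda,u][\lambda,v]).
\]
Then $K=\varphi(k)^{-1}\sum_\eta\tau(\overline\eta)\eta(\alpha)f_{\eta,\lambda}$, where $\tau$ is the Gauss sum. Hence, for any function $b$ on $\PP\times\PP$,
\[
\|Kb\|^2=\frac1{\varphi(k)}\sum_\eta|\tau(\overline\eta)|^2\sum_\lambda\Big|\sum_{u,v}b(u,v)f_{\eta,\lambda}(u,v)\Big|^2.
\]
For primitive $\eta$ we have $|\tau(\overline\eta)|^2=k\le2\varphi(k)$. For imprimitive $\eta$ the Gauss sum vanishes unless $k=p$. In that case $\eta$ is principal, $|\tau(\overline\eta)|=1$, and its contribution is $O(k^2\|b\|^2)$ by Cauchy's inequality.

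Divide the primitive characters into three classes. The first holds the real ones; it consists of the Legendre symbol if $k=p$, and is empty otherwise. Divide the rest into two classes, neither containing a conjugate pair. The norm of a Gram matrix is at most its largest absolute row sum. So it is enough to show that
\begin{equation}\label{eq:gram}
\sum_{\eta',\lambda'}|\langle f_{\eta,\lambda},f_{\eta',\lambda'}\rangle|\le2k^2,
\end{equation}
where $\eta'$ runs over the class of $\eta$.

Let $c=\gcd([\lambda,\lambda'],k)$. After a linear change of coordinates, we may suppose that $[\lambda,u]=u_1$ and that $[\lambda',u]$ is a unit multiple of $u_1+cu_2$. This multiplies $[u,v]$ by a constant unit. Only the points $u=(1,x)$ and $v=(1,y)$ contribute to the inner product, so up to a factor of modulus $1$ it equals
\[
\Gamma=\sum_{\substack{x,y\md k\\ p\nmid y-x}}(\eta\overline{\eta'})(y-x)\ \eta'\big((1+cx)(1+cy)\big).
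\]
For a unit $t=1+cj$, the substitution $(x,y)\mapsto(tx+j,ty+j)$ multiplies each of $y-x$, $1+cx$ and $1+cy$ by $t$. Thus $\Gamma=(\eta\eta')(t)\Gamma$. For a unit $t\equiv1\md{k/c}$, the substitution $(x,y)\mapsto(tx,ty)$ gives $\Gamma=(\eta\overline{\eta'})(t)\Gamma$. So $\Gamma=0$ unless
\begin{equation}\label{eq:cond}
\cond(\eta\eta')\mid c\qquad\text{and}\qquad\cond(\eta\overline{\eta'})\mid k/c.
\end{equation}

Suppose that $\eta$ is not real. Then $\cond(\eta^2)=k$ if $p$ is odd. If $p=2$, then $\eta^2(1+k/4)=\eta(1+k/2)=-1$, so $\cond(\eta^2)\ge k/2$. Hence \eqref{eq:cond} forces $\max(c,k/c)\ge k/2$. It also forces $c>2$, because $\eta\eta'$ is not principal. It follows that $c\ge k/2$. This leaves at most two choices of $\lambda'$, and \eqref{eq:cond} then gives $\eta'=\eta$. Since $|\Gamma|\le k^2$, we obtain \eqref{eq:gram}.

If $\eta=\eta'$ is the Legendre symbol and $\lambda'\ne\lambda$, then $c=1$ and $\Gamma=\sum_{x\ne y}\eta(xy)=1-p$. So \eqref{eq:gram} holds in this case too.
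\end{proof}

\section{Lattices and the shifted divisor sum}\label{sec:lattices}

We now prove Theorem \ref{thm:shifted}. We may assume $d\ll N^2$, since otherwise $S$ is empty.

\subsection{A bilinear form}
For a unit $a$ modulo $d$, let
\[
\Lambda_a=\{(m,n)\in\Z^2:m\equiv an\md d\}.
\]
In each term of \eqref{eq:S}, both vectors lie in $\Lambda_a$ for exactly one $a$. Choose a reduced basis of each $\Lambda_a$. That is, write $\Lambda_a=g_a\Z^2$, where $\det g_a=d$ and the lengths of the two columns of $g_a$ have product at most $2d$. Define $\lambda_a\in\Z^2$ by requiring that $[\lambda_a,u]$ be the second coordinate of $g_au$. It is primitive, because $(a,1)\in\Lambda_a$.

Write $(m,n)=g_au$ and $(m',n')=g_av$. Then
\[
h=[u,v],\qquad m'n\equiv a[\lambda_a,u][\lambda_a,v]\pmod k.
\]
Moreover, $g_au\in\mathcal P_d$ if and only if $u$ is primitive and $[\lambda_a,u]$ is prime to $d$. (If $u$ is primitive, then $\gcd(m,n)$ divides $d$, since $\adj(g_a)g_au=du$.)

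At the cost of a factor $O(\log2d)$, we restrict $a$ to the set $\mathcal A$ on which the first column of $g_a$ has length in $[Y,2Y)$, for some $Y$. For $a\in\mathcal A$ we have
\[
g_a=\gamma_a\Delta,\qquad\Delta=\begin{pmatrix}Y&0\\0&d/Y\end{pmatrix},
\]
where $\gamma_a\in\mathrm{SL}_2(\R)$ has bounded entries. Let $\mathcal V$ be the set of primitive $u$ with $|\Delta u|\asymp N$. Let $\mathcal U$ be the set of $(u,v)\in\mathcal V^2$ with $0<|[u,v]|\ll H$. The constants here are chosen to cover the support of $W$, and neither set depends on $a$. There are only four primitive vectors on the axes, so
\begin{equation}\label{eq:V}
|\mathcal V|\ll1+\frac NY\cdot\frac{NY}d\ll\frac{N^2}d.
\end{equation}
The part of $S$ under consideration is
\[
\sum_{a\in\mathcal A}\sum_{(u,v)\in\mathcal U}K(\ell\overline a,\lambda_a;u,v)\cdot\mathbf 1_{\gcd([\lambda_a,u][\lambda_a,v],d)=1}\cdot W\Big(\gamma_a\frac{\Delta u}N,\gamma_a\frac{\Delta v}N,\frac{[u,v]}H\Big).
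\]

We separate $a$ from $(u,v)$ in the last two factors. By Fourier inversion,
\[
W(\gamma_ax,\gamma_ay,z)=\int_{\R^5}\widehat W_a(\xi)\,e(\xi\cdot(x,y,z))\,d\xi,\qquad\widehat W_a(\xi)\ll(1+|\xi|)^{-6},
\]
uniformly in $a$. Next, for each prime $p\mid d$, number the points of $\PP^1(\mathbb F_p)$, and let $\iota(u)\in\Z$ be the number of the point defined by a primitive vector $u$. Then
\[
\mathbf 1_{p\nmid[\lambda_a,u]}=1-\int_0^1e(\theta\iota(\lambda_a))\,e(-\theta\iota(u))\,d\theta,
\]
and likewise for $v$. So the product of the two factors is an integral of products $\beta_a\beta'_{u,v}$ with $|\beta_a|,|\beta'_{u,v}|\le1$, against a measure of total mass $\ll\prod_{p\mid d}4\ll d^\eps$.

For $\mathfrak c\in\mathcal C$, let $\mu(\mathfrak c)$ be the number of $a\in\mathcal A$ such that $(\ell\overline a,\lambda_a)$ reduces to $\mathfrak c$. For $P,Q\in\PP$, let $\nu(P,Q)$ be the number of $(u,v)\in\mathcal U$ that reduce to $(P,Q)$. Collecting terms and applying Lemma \ref{lem:sieve}, we obtain
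\begin{equation}\label{eq:bilinear}
S\ll d^\eps k\,\max_Y\|\mu\|_2\|\nu\|_2.
\end{equation}

\subsection{The two spacing problems}

\begin{lemma}\label{lem:columns}
We have $\|\nu\|_2\ll(1+H/k)N^2/d$.
\end{lemma}

\begin{proof}
Fix $u\in\mathcal V$ and $Q\in\PP$, and consider the $v$ that reduce to $Q$ and satisfy $(u,v)\in\mathcal U$. Let $v_0$ be one of them. For any other,
\[
[v_0,v]\,u=[u,v]\,v_0-[u,v_0]\,v.
\]
Applying $\Delta$ and taking lengths gives $[v_0,v]\ll H$. Also $k\mid[v_0,v]$, so $[v_0,v]$ takes $O(1+H/k)$ values. Each value determines $v$ up to adding an integer multiple of the primitive vector $v_0$. This leaves $O(1)$ choices, since $|\Delta v|\asymp|\Delta v_0|$.

Let $r(P)$ count the elements of $\mathcal V$ that reduce to $P$. We have shown that $\nu(P,Q)\ll(1+H/k)r(P)$, and by symmetry the same holds with $r(Q)$. Hence
\[
\|\nu\|_2^2\ll(1+H/k)^2\sum_{P,Q}r(P)r(Q)=(1+H/k)^2|\mathcal V|^2,
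\]
and the lemma follows from \eqref{eq:V}.
\end{proof}

\begin{lemma}\label{lem:rows}
We have $\|\mu\|_2\ll d^{1+\eps}/k$.
\end{lemma}

\begin{proof}
The quantity $\|\mu\|_2^2$ counts the pairs $a,b\in\mathcal A$ for which some unit $t$ satisfies
\begin{equation}\label{eq:coincide}
\lambda_b\equiv t\lambda_a,\qquad a\equiv t^2b\pmod k.
\end{equation}
To such a pair attach the rational matrix $M=g_bg_a^{-1}=\gamma_b\gamma_a^{-1}$. It has determinant $1$ and bounded entries, and $M\Lambda_a=\Lambda_b$. In particular, $M$ and $a$ determine $b$.

We first count the matrices $M$. Modulo $k$, all four rows of $g_a$ and $g_b$ are multiples of the second row of $g_a$. Each entry of $dM=g_b\adj(g_a)$ is the determinant of two of these rows, and so is divisible by $k$. Hence the least common denominator $E$ of the entries of $M$ divides $d/k$. Write
\[
M=\frac1E\begin{pmatrix}x_1&x_2\\x_3&x_4\end{pmatrix},\qquad x_1x_4-x_2x_3=E^2,\quad x_i\ll E,\quad\gcd(x_1,x_2,x_3,x_4,E)=1.
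\]
One of $x_1x_4$ and $x_2x_3$ is nonzero. Choosing the two factors of the other product and using the divisor bound, we see that there are $O(E^{2+\eps})$ matrices for each $E$.

Now fix $M$ and count the $a$. The vectors $M(a,1)$ and $M^{-1}(b,1)$ are integral, so
\[
x_4\equiv-ax_3,\qquad x_1\equiv bx_3,\qquad x_2\equiv-ax_1\pmod E.
\]
Therefore $x_3$ is prime to $E$, and $M$ determines both $a$ and $b$ modulo $E$. Put $k_0=\gcd(E,k)$. The second congruence in \eqref{eq:coincide} then leaves $O(d^\eps)$ values of $t$ modulo $k_0$. The first, applied to the integer vector $g_a^{-1}(a,1)$, says that the second coordinate of $M(a,1)$ is congruent to $t$ modulo $k$. In other words,
\[
x_3a+x_4\equiv Et\pmod{Ek}.
\]
So each value of $t$ modulo $k_0$ determines $a$ modulo $Ek_0$, which divides $d$. There are thus $O(d^{1+\eps}/(Ek_0))$ possibilities for $a$. Altogether
\begin{equation}\label{eq:last}
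\|\mu\|_2^2\ll d^{1+\eps}\sum_{E\mid d/k}\frac E{\gcd(E,k)}=\frac{d^{1+\eps}}k\sum_{E\mid d/k}\lcm(E,k)\ll\frac{d^{2+\eps}}{k^2},
\end{equation}
because both $E$ and $k$ divide $d/k$.
\end{proof}

\subsection{Completion of the proof}
Inserting Lemmas \ref{lem:columns} and \ref{lem:rows} into \eqref{eq:bilinear} gives
\[
S\ll d^\eps\cdot k\cdot\frac dk\cdot\frac{N^2}d\Big(1+\frac Hk\Big)=d^\eps N^2\Big(1+\frac Hk\Big).
\]
This proves Theorem \ref{thm:shifted}, and hence Theorems \ref{thm:fourth}, \ref{thm:cubic} and \ref{thm:weyl}. \qed

\medskip
\noindent\textit{Remark.} Only the last step of \eqref{eq:last} uses $k^2\mid d$ rather than $k\mid d$. That step is the source of the threshold $q^*$ in \eqref{eq:fourth}.

\end{document}
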